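# Yang–Mills measure with boundary conditions and the master field on the cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $SU(N)$ Yang–Mills measure on a surface whose boundary holonomies lie in prescribed conjugacy classes. For the disc and the cylinder, we prove that the normalized trace of the holonomy of every loop of finite length has a deterministic limit as $N\to\infty$, assuming only that the boundary spectra converge. The Brownian bridge between two conjugacy classes converges correspondingly in non-commutative distribution. Its limiting moments are entire functions of the times, and are recovered from data at a single time by a completed form of the Makeenko–Migdal equations. On every compact oriented surface, with arbitrary boundary conditions, we prove concentration for all loops lying in a disc or in a collar of the boundary.

## 1 Introduction

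The Yang–Mills measure on a surface assigns a random element of a compact group, its holonomy, to each path. On a surface with boundary, the conjugacy class of each boundary holonomy can be prescribed, as in the constructions of Sengupta [26] and Lévy [19]. Singer [27] asked whether the traces of loop holonomies become deterministic when the rank of the group is large. The limit, called the master field, was obtained on the plane by Xu [30], Anshelevich & Sengupta [1] and Lévy [20], on the sphere by Dahlqvist & Norris [9], and on closed orientable surfaces of positive genus by Dahlqvist & Lemoine [8] and Dahlqvist [7].

Our subject is the same question under boundary conditions. Gross & Matytsin [13] raised it for the cylinder in 1994. They predicted that the spectrum of a loop parallel to the boundary moves like a fluid on the circle. The character sums are now signed, and Zelditch [31] and Tate & Zelditch [28] found that the heuristics applied to them can fail. Hall [15] conjectured, for $U(N)$ on a general surface, that powers of a simple loop in a disc have convergent means and vanishing variances. To our knowledge, the existence of the master field for general boundary conditions has not been established even on the disc. The closest results concern the Hermitian analogue, for which Guionnet & Zeitouni [14] found the free energy and Belinschi, Guionnet & Huang [3] proved convergence in non-commutative distribution.

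Theorem 2.1 settles the question for $SU(N)$ on the disc and the cylinder, for all loops of finite length and all limiting boundary spectra. Theorem 2.3 proves the variance part of Hall's conjectures for $SU(N)$, on every compact oriented surface and with arbitrary boundary conditions.

We take from Dahlqvist & Norris [9] the idea on which the proof is organized. One treats simple loops first, as a Coulomb gas. One then passes to all loops by the Makeenko–Migdal equations [21, 10], which are differential equations in the areas. Each stage needs a new ingredient.

First, the positive ensemble of highest weights used in [9] is no longer available. We show instead that the eigenvalues of the holonomy form a log-concave ensemble. For this we apply Okounkov's argument for multiplicities [24] to the algebra of conformal blocks, studied by Manon [22]. Log-concavity is also central to the work of Narayanan & Sheffield [23] on sums of Hermitian matrices. For products of unitary matrices, François & Tarrago [12] express the relevant density as a sum of volumes of polytopes, from which log-concavity is not apparent.

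Second, the Makeenko–Migdal equations leave one area derivative undetermined. On the sphere this does no harm, since all the area can be moved into two faces. On the cylinder the two boundary faces obstruct that reduction. We identify the missing derivative as the insertion of a function of one simple holonomy. We also prove that Wilson loop expectations are analytic in the areas, uniformly in $N$. An induction on the order of differentiation then takes the place of the induction on crossings in [9].

We do not prove convergence of the means on other surfaces with boundary. For a sphere with three or more holes, this is tied to the asymptotics of the multiplicative Horn problem, which we leave open. Nor do we treat $U(N)$, where a sum over the degree of the bundle obstructs our log-concavity argument.

Section 2 states the results and Section 3 collects heat kernel estimates. Sections 4 and 5 deal with concentration and convergence for simple loops. Section 6 treats general words in the Brownian bridge, and Section 7 concludes.

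## 2 Setting and statement of the main results

### 2.1 Yang–Mills measure on a surface with boundary

Let $G=SU(N)$ with $N\ge2$, and write $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Give the Lie algebra $\mathfrak g$ the inner product $\langle X,Y\rangle=N\operatorname{Tr}(XY^*)$, with norm $|X|$, and fix an orthonormal basis $(X_a)$. For any matrices $A,A'$,

$$
\begin{aligned}
\sum_a\operatorname{tr}(X_aAX_aA')&=-\operatorname{tr}A\operatorname{tr}A'+N^{-2}\operatorname{tr}(AA'),\\
\sum_a\operatorname{tr}(X_aA)\operatorname{tr}(X_aA')&=N^{-2}\big(\operatorname{tr}A\operatorname{tr}A'-\operatorname{tr}(AA')\big).
\end{aligned}\tag{2.1}
$$

We write $\|A\|$ for the operator norm and $\|A\|_p=(\operatorname{tr}(A^*A)^{p/2})^{1/p}$. Set

$$
L_X\varphi(g)=\tfrac d{ds}\big|_{s=0}\varphi(e^{sX}g),\qquad L_a=L_{X_a},\qquad\nabla\varphi=\sum_a(L_a\varphi)X_a .
$$

Let $P_t$ be the semigroup generated by $\frac12\sum_aL_a^2$, and $p_t$ its kernel with respect to normalized Haar measure. Let $\sigma_x$ be the uniform law on the conjugacy class of $x$. The function

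$$
K_t(x,y)=\int p_t(xg^{-1})\,\sigma_y(dg)
$$

is positive, symmetric, and a class function of each variable.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\mathcal P$ be the compact space of probability measures on $\mathbb T$, with the Wasserstein distance $d$ of order one. Set $\hat\mu(k)=\int e^{ik\theta}\mu(d\theta)$, and let $\mu_g$ be the empirical distribution of the eigenangles of $g$. Functions on $\mathbb T$ are applied to $g$ through its eigenangles.

A *surface* will be compact, connected and oriented, with a smooth area measure. We fix a Riemannian metric inducing this measure for which the boundary is geodesic. Assign a conjugacy class to each boundary component. The Yang–Mills holonomy field $(H_\gamma)$ is then a multiplicative process indexed by paths of finite length. It is continuous in probability for convergence in length with fixed endpoints. On a graph which contains the boundary and has discs for faces, its law is

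$$
Z^{-1}\prod_fp_{|f|}(h_{\partial f})\,dh ,
$$

where $dh$ is Haar measure on the edges, conditioned on the boundary holonomies. For genus $\mathsf g$, area $T$ and positively oriented boundary classes $x_1,\dots,x_b$,

$$
Z=\sum_\lambda e^{-c_\lambda T/2}\,d_\lambda^{\,2-2\mathsf g-b}\prod_{j=1}^b\chi_\lambda(x_j).\tag{2.2}
$$

Here $\chi_\lambda,d_\lambda,c_\lambda$ are the irreducible characters, their dimensions and their Casimir numbers. On a cylinder we orient the two boundary circles in parallel, so that $Z=K_T(x,y)$. A disc is treated as the case $x=1$.

Call $D\subset\Sigma$ a *cap* if it is a smooth closed disc in the interior, or a smooth closed annulus with one boundary circle in $\partial\Sigma$ and the other in the interior. Write $\gamma$ for the boundary circle of $D$ in the interior of $\Sigma$, and $a$ for the area of $D$. Write $x$ for the condition on the other circle, with $x=1$ for a disc. We use the following Markov property [19, Chapters 3 and 4].

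**(Y1)** The class of $H_\gamma$ has law proportional to $K_a(x,y)Z'(y)\,dy$, where $Z'(y)$ is the partition function of the complementary surface with condition $y$ on $\gamma$. Given this class, the traces of holonomies of loops in $D$ are those of the Yang–Mills field on $D$ with boundary conditions $x,y$.

### 2.2 Brownian bridges between conjugacy classes

The *Brownian bridge from $x$ to $y$* is the continuous process $(U_t:t\in[0,T])$ whose law at times $0=t_0<\dots<t_n=T$ is

$$
K_T(x,y)^{-1}\prod_{k=1}^np_{t_k-t_{k-1}}(g_kg_{k-1}^{-1})\;\sigma_x(dg_0)\,dg_1\cdots dg_{n-1}\,\sigma_y(dg_n).
$$

The lasso generators of [19, Proposition 2.4.2] relate it to the holonomy field as follows.

**(Y2)** Take a graph as above in a cylinder or disc with boundary conditions $x,y$. Its faces can be ordered as $f_1,\dots,f_n$ so that the following holds, with $t_k=|f_1|+\dots+|f_k|$. For each loop $l$ in the graph, $\operatorname{tr}H_l$ has the law of the trace of a word in $U_{t_0}^{\pm1},\dots,U_{t_n}^{\pm1}$. The word does not depend on $N,x,y$. For the boundary of $f_k$, it is $(U_{t_k}U_{t_{k-1}}^{-1})^{\pm1}$.

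### 2.3 Convergence to the master field on the cylinder

Let $\mu_0,\mu_1\in\mathcal P$, and let $x_N,y_N\in SU(N)$ satisfy

$$
\mu_{x_N}\to\mu_0,\qquad\mu_{y_N}\to\mu_1.\tag{2.3}
$$

**Theorem 2.1.** *Let $\Sigma$ be a cylinder, or a disc, in which case $x_N=1$. For every loop $l$ of finite length in $\Sigma$ there is a number $\Phi^\Sigma_{\mu_0,\mu_1}(l)$ such that, under any boundary conditions satisfying (2.3),*

$$
\operatorname{tr}H_l\to\Phi^\Sigma_{\mu_0,\mu_1}(l)\quad\text{in }L^2\text{ as }N\to\infty .
$$

*The limit is continuous in $(\mu_0,\mu_1)$. It is continuous in $l$ for convergence in length with fixed base point.*

We will deduce this from a statement about the bridge from $x_N$ to $y_N$.

**Theorem 2.2.** *Assume (2.3). Let $w$ be a word in $n$ letters and their inverses, and let $0\le t_1\le\dots\le t_n\le T$. Then $\operatorname{tr}w(U_{t_1},\dots,U_{t_n})$ converges in $L^2$ to a constant depending only on $w$, the times, $T$, $\mu_0$ and $\mu_1$. As a function of the times, this constant is the restriction of an entire function on $\mathbb C^n$.*

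### 2.4 Concentration on an arbitrary surface

**Theorem 2.3.** *Let $\Sigma$ be any surface, with boundary conditions depending arbitrarily on $N$. Let $D$ be a cap, with $\gamma,a,x$ as above. Then, for all $N$ and all $n\in\mathbb Z$,*

$$
\operatorname{Var}(\operatorname{tr}H_\gamma^n)\le\frac{an^2}{N^2}.
$$

*Moreover, with $\bar\mu_N=\mathbb E\,\mu_{H_\gamma}$, for every loop $l$ of finite length in $D$,*

$$
\operatorname{tr}H_l-\Phi^D_{\mu_x,\bar\mu_N}(l)\to0\quad\text{in }L^2 .
$$

*In particular $\operatorname{Var}(\operatorname{tr}H_l)\to0$.*

### 2.5 Outline of the main argument

Each $g\in G$ is conjugate to $e^{i\theta}=\operatorname{diag}(e^{i\theta_j})$ for a unique point $\theta=\theta(g)$ of the alcove

$$
\mathcal A=\Big\{\theta\in\mathbb R^N:\theta_1\ge\dots\ge\theta_N\ge\theta_1-2\pi,\ \sum_j\theta_j=0\Big\}.
$$

The first step is proved in Section 4.

**Proposition 2.4.** *In the setting of Theorem 2.3, the density of $\theta(H_\gamma)$ on $\mathcal A$ is the product of $\exp(-N\sum_j\theta_j^2/(2a))$ and a log-concave function.*

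By Caffarelli's theorem [5], such a law is the image under a 1-Lipschitz map of the Gaussian law with covariance $a/N$. The Gaussian Poincaré inequality then gives the variance bound of Theorem 2.3. Gaussian concentration gives, for real $\varphi\in C^1(\mathbb T)$,

$$
\mathbb P\big(|\mu_{H_\gamma}(\varphi)-\bar\mu_N(\varphi)|>\varepsilon\big)\le2\exp\Big(-\frac{N^2\varepsilon^2}{2a\|\varphi'\|_\infty^2}\Big).\tag{2.4}
$$

The second step is proved in Section 5. For $r\in(0,T)$, define a Hermitian matrix $b_r(g)$ by

$$
\nabla\log K_r(\cdot,x_N)(g)=ib_r(g).
$$

Thus $ib_r(U_r)$ is the drift of the time-reversed bridge.

**Proposition 2.5.** *Assume (2.3) and let $r\in(0,T)$. There exist $\nu_r\in\mathcal P$ and $f_r\in L^\infty(\nu_r)$, depending only on $r,T,\mu_0,\mu_1$, such that $\mu_{U_r}\to\nu_r$ in probability and, for every trigonometric polynomial $q$,*

$$
\limsup_{N\to\infty}\mathbb E\|b_r(U_r)-q(U_r)\|_1\le\int|f_r-q|\,d\nu_r .
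$$

The third step, in Section 6, proves Theorem 2.2. It shows also that the limits at all times are determined by the pair $(\nu_r,f_r)$ for any single $r$.

## 3 Heat kernel estimates

### 3.1 Semi-convexity and the drift

Let $B$ be a Brownian motion in $\mathfrak g$, and let $V$ solve $dV=(\circ dB)V$ with $V_0=1$. For continuous $\varphi$,

$$
P_t\varphi(e^Xg)=\mathbb E\Big[\varphi(V_tg)\exp\Big(\frac{\langle X,B_t\rangle}t-\frac{|X|^2}{2t}\Big)\Big].\tag{3.1}
$$

To see this, note that $e^{sX/t}V_s$ solves the same equation, driven by $sX/t+\int_0^s\mathrm{Ad}(e^{uX/t})\,dB_u$. The stochastic integral is a Brownian motion. By the Cameron–Martin formula, the right-hand side of (3.1) is therefore $\mathbb E\varphi(e^XV_tg)$. This equals $P_t\varphi(e^Xg)$, because the law of $V_t$ is invariant under conjugation.

Part (a) of the next lemma is a case of Hamilton's matrix Harnack inequality [16]. Set $F^N_t=N^{-2}\log K_t$.

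**Lemma 3.1.** *Let $h=K_t(\cdot,y)$ and write $\nabla\log h=ib$. For all $g\in G$ the following hold.*

*(a) For $X\in\mathfrak g$, the function $s\mapsto\log h(e^{sX}g)+s^2|X|^2/(2t)$ is convex.*

*(b) We have $\|b(g)\|\le2\pi/t$.*

*(c) We have $b(g)=\beta(g)$ for a real function $\beta$ on the eigenangles of $g$, depending on $g$. When $\beta$ is lifted periodically to $\mathbb R$, the function $\beta(\theta)+\theta/t$ is non-decreasing.*

*(d) We have $|F^N_t(g,y)-F^N_t(g',y)|\le(4\pi/t)\,d(\mu_g,\mu_{g'})$ for all $g'\in G$, and $|F_t^N|\le4\pi^2/t$.*

*Proof.* (a) Apply (3.1) at time $t-\varepsilon$ with $\varphi=K_\varepsilon(\cdot,y)$. The logarithm of a Laplace transform is convex. Now let $\varepsilon\to0$.

(b) Let $v,w$ be orthonormal vectors and take $X=i(vv^*-ww^*)$. The function $\psi(s)=\log h(e^{sX}g)$ is $2\pi$-periodic and satisfies $\psi''\ge-2N/t$. Since $\psi'$ has mean zero over a period, $|\psi'(0)|\le2\pi N/t$. But $\psi'(0)=N(v^*b(g)v-w^*b(g)w)$. So any two eigenvalues of the traceless matrix $b(g)$ differ by at most $2\pi/t$.

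(c) Since $h$ is a class function, $b(g)$ commutes with every unitary that commutes with $g$. Hence it is a function of $g$. Let $\theta<\theta'$ represent distinct eigenvalues, with unit eigenvectors $v,w$, and take $X=i(\theta'-\theta)(vv^*-ww^*)$. The matrices $e^{sX}g$ and $e^{(1-s)X}g$ have the same spectrum, so $\psi(s)=\log h(e^{sX}g)$ satisfies $\psi'(1)=-\psi'(0)$. By (a),

$$
N(\theta'-\theta)(\beta(\theta)-\beta(\theta'))=\psi'(0)\le N(\theta'-\theta)^2/t .
$$

(d) Match the eigenangles of $g$ and $g'$ optimally, with displacements $\alpha_j$. Then $\sum_j\alpha_j\in2\pi\mathbb Z$. Subtracting this sum from $\alpha_1$, we obtain displacements with zero sum and $\sum_j|\alpha_j|\le2N\,d(\mu_g,\mu_{g'})$. Integrate (b) along the resulting path of diagonal matrices. The last bound follows because $\int h\,dg=1$, so that $h$ takes the value $1$. ∎

**Lemma 3.2.** *For the bridge from $x$ to $y$ we have $\mathbb E\|U_t-U_s\|_2^2\le C_T|t-s|$, with $C_T$ independent of $N,x,y$.*

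*Proof.* The bridge is a Doob transform of Brownian motion. Its driving noise has drift $\nabla\log K_{T-t}(\cdot,y)(U_t)$, of operator norm at most $4\pi/T$ for $t\le T/2$. By Itô's formula, for $s\le t\le T/2$,

$$
\mathbb E\operatorname{Re}\operatorname{tr}(U_tU_s^{-1})\ge1-(\tfrac12+4\pi/T)(t-s).
$$

This is the required bound on $[0,T/2]$. Time reversal and the triangle inequality complete the proof. ∎

### 3.2 Derivatives of higher order

**Lemma 3.3.** *Let $h=K_\eta(\cdot,y)$ and $m\ge1$. Let $\Theta:\mathfrak g^m\to\mathbb C$ be multilinear, with $|\Theta(Y_1,\dots,Y_m)|\le\prod_j\|Y_j\|$. Then*

$$
\Big|\sum_{a_1,\dots,a_m}\Theta(X_{a_1},\dots,X_{a_m})\,L_{a_1}\cdots L_{a_m}h\Big|\le(C_\eta\sqrt m)^m\,h ,
$$

*where $C_\eta$ depends only on $\eta$.*

*Proof.* Differentiating (3.1) gives Bismut's formula $L_aP_s\varphi(g)=s^{-1}\mathbb E[\langle X_a,B_s\rangle\varphi(V_sg)]$. Take $s=\eta/(2m)$ and $\varphi=K_{\eta/2}(\cdot,y)$. As $P_s$ commutes with each $L_a$,

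$$
L_{a_1}\cdots L_{a_m}h=(L_{a_1}P_s)\cdots(L_{a_m}P_s)\varphi .
$$

By the Markov property, the sum in the statement, evaluated at $g$, equals

$$
h(g)\,\mathbb E_{\mathbb Q}\,\Theta\Big(\frac{B_s}s,\frac{B_{2s}-B_s}s,\dots,\frac{B_{ms}-B_{(m-1)s}}s\Big),
$$

where $\mathbb Q$ has density $\varphi(V_{\eta/2}g)/h(g)$. Under $\mathbb Q$, the process $B$ is a Brownian motion $\tilde B$ plus a drift. By Lemma 3.1(b), the drift has operator norm at most $4\pi/\eta$. The increments of $\tilde B$ are independent, and the standard bound for Gaussian Hermitian matrices gives $\mathbb E\|\tilde B_s\|\le c\sqrt s$ with $c$ absolute. So the expectation has modulus at most $(c/\sqrt s+4\pi/\eta)^m$. ∎

## 4 Log-concavity for simple loops

Set $J(\theta)=\prod_{j<k}2\sin((\theta_j-\theta_k)/2)$, which is positive in the interior of $\mathcal A$. By Weyl's integration formula, the image of Haar measure on $\mathcal A$ is proportional to $J^2d\theta$. We use throughout Prékopa's theorem [25] that marginals of log-concave functions are log-concave.

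### 4.1 The cylinder

By Weyl's character formula, the functions $J(\theta)\chi_\lambda(e^{i\theta})$ form a complete system of Dirichlet eigenfunctions on $\mathcal A$. Hence, up to a constant factor,

$$
J(\theta)J(\theta')K_t(e^{i\theta},e^{i\theta'})
$$

is the transition density of Brownian motion with covariance $t/N$, killed on leaving $\mathcal A$. This density is a multiple of $\exp(-N\sum_j(\theta_j-\theta_j')^2/(2t))$ times the probability that a Euclidean Brownian bridge stays in $\mathcal A$. Since $\mathcal A$ is convex, that probability is log-concave in $(\theta,\theta')$, as one sees by discretizing time. So the displayed function is jointly log-concave. Moreover,

$$
\theta\mapsto e^{N\sum_j\theta_j^2/(2t)}J(\theta)K_t(x,e^{i\theta})\quad\text{is log-concave.}\tag{4.1}
$$

This follows at once when $x$ has distinct eigenvalues, and then for all $x$ by continuity.

### 4.2 The pair of pants

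Let $g_1,g_2$ be independent and Haar distributed, and let $g_3=(g_1g_2)^{-1}$. Write $\mathsf m$ for the law of $(\theta(g_1),\theta(g_2),\theta(g_3))$ on $\mathcal A^3$. By Schur orthogonality, $\mathsf m$ is characterized by

$$
\int\prod_{j=1}^3\chi_{\kappa^j}(e^{i\theta^j})\,d\mathsf m=\frac{1\{\kappa^1=\kappa^2=\kappa^3\}}{d_{\kappa^1}}.\tag{4.2}
$$

**Lemma 4.1.** *The measure $\mathsf m$ is proportional to $J(\theta^1)J(\theta^2)J(\theta^3)\,\mathsf n$, where $\mathsf n$ is a linear image of the uniform law on a compact convex set.*

Following Witten [29], we approximate $\mathsf m$ by dimensions of spaces of conformal blocks. We first state the results that we need.

Index the irreducible representations by $\lambda=(\lambda_1\ge\dots\ge\lambda_N=0)$, and let $\Lambda_k=\{\lambda:\lambda_1\le k\}$. Let $\mathcal R$ be the algebra generated by the minors of a generic $N\times N$ matrix that use its first $m$ columns, for $1\le m<N$. The Lie algebra $\mathfrak{sl}_N$ acts on $\mathcal R$ by derivations. Classically, $\mathcal R=\bigoplus_\lambda\mathcal R_\lambda$, where $\mathcal R_\lambda$ is dual to the representation $\lambda$ and consists of polynomials of degree $\sum_j\lambda_j$. Also $\mathcal R_\lambda\mathcal R_{\lambda'}\subseteq\mathcal R_{\lambda+\lambda'}$.

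Let $E^{(j)}$ denote the highest root vector acting on the $j$th factor of $\mathcal R^{\otimes3}$. Fix distinct $z_1,z_2,z_3\in\mathbb C$ and set $\mathsf D=\sum_jz_jE^{(j)}$. For $\boldsymbol\lambda\in\Lambda_k^3$, define

$$
\mathcal C_k(\boldsymbol\lambda)=\{f\in(\mathcal R_{\lambda^1}\otimes\mathcal R_{\lambda^2}\otimes\mathcal R_{\lambda^3})^{\mathfrak{sl}_N}:\mathsf D^{k+1}f=0\}.
$$

This is the space of conformal blocks of level $k$ on the three-pointed sphere [2, Proposition 4.1]. Its dimension is given by the Verlinde formula [2]:

$$
\dim\mathcal C_k(\boldsymbol\lambda)=\sum_{\kappa\in\Lambda_k}\frac{S_{\lambda^1\kappa}S_{\lambda^2\kappa}S_{\lambda^3\kappa}}{S_{0\kappa}},\qquad S_{\lambda\kappa}=s_kJ(\theta_\lambda)\overline{\chi_\kappa(e^{i\theta_\lambda})}.\tag{4.3}
$$

Here $\theta_\lambda\in\mathcal A$ is the vector with entries $2\pi(\lambda_j-j)/(k+N)$, recentred to have zero sum. The constant $s_k>0$ is such that the symmetric matrix $S$ is unitary.

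We also use a theorem of Kaveh & Khovanskii [18, Section 1]. Let $\Gamma_k\subset\mathbb Z^p$ be non-empty sets such that $\Gamma_k+\Gamma_l\subseteq\Gamma_{k+l}$ and $\bigcup_k\Gamma_k/k$ is bounded. Then the uniform law on $\Gamma_k/k$ converges weakly to the uniform law on the closed convex hull of $\bigcup_k\Gamma_k/k$, taken within its affine span.

*Proof of Lemma 4.1.* Throughout, $N$ is fixed and $k\to\infty$. Since $\mathsf D$ is a derivation,

$$
\mathcal C_k(\boldsymbol\lambda)\,\mathcal C_l(\boldsymbol\lambda')\subseteq\mathcal C_{k+l}(\boldsymbol\lambda+\boldsymbol\lambda').
$$

For a non-zero polynomial $f$, let $v(f)$ be the exponent of its leading monomial in lexicographic order. Set

$$
\Gamma_k=\{(\boldsymbol\lambda,v(f)):\boldsymbol\lambda\in\Lambda_k^3,\ f\in\mathcal C_k(\boldsymbol\lambda)\setminus\{0\}\}.
$$

These sets contain $0$ and satisfy the hypotheses just stated. Exactly $\dim\mathcal C_k(\boldsymbol\lambda)$ points of $\Gamma_k$ lie above $\boldsymbol\lambda$.

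Let $\mathsf n_k$ be the probability measure on $\mathcal A^3$ which gives $(\theta_{\lambda^1},\theta_{\lambda^2},\theta_{\lambda^3})$ a mass proportional to $\dim\mathcal C_k(\boldsymbol\lambda)$. Then $\mathsf n_k$ converges weakly to a measure $\mathsf n$ of the required form.

The spaces $\mathcal C_k(\boldsymbol\lambda)$ are non-zero when $\boldsymbol\lambda$ is a permutation of $(\lambda,\lambda^*,0)$, where $\lambda^*$ is the dual weight. Choose $\lambda$ with $\lambda/k$ in the interior of the alcove and average the three cyclic permutations. This shows that the convex support of $\mathsf n$ meets the interior of $\mathcal A^3$. So $\int\prod_jJ(\theta^j)\,d\mathsf n>0$.

Let $\mathsf m_k$ be the probability measure proportional to $\prod_jJ(\theta^j)\,\mathsf n_k$. By (4.3) and the unitarity of $S$, for fixed $\kappa^1,\kappa^2,\kappa^3$ and large $k$,

$$
\int\prod_j\chi_{\kappa^j}(e^{i\theta^j})\,d\mathsf m_k=1\{\kappa^1=\kappa^2=\kappa^3\}\,\frac{S_{00}}{S_{0\kappa^1}} .
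$$

Since $\theta_0\to0$, the last ratio tends to $1/d_{\kappa^1}$. By (4.2), $\mathsf m_k\to\mathsf m$ weakly, and the lemma follows. ∎

### 4.3 Proof of Proposition 2.4

We claim that, for any surface with $b\ge1$ boundary components and positive area, the function

$$
(\theta^1,\dots,\theta^b)\mapsto Z(e^{i\theta^1},\dots,e^{i\theta^b})\prod_jJ(\theta^j)\tag{4.4}
$$

is log-concave on $\mathcal A^b$. Inversion in $G$ acts linearly on $\mathcal A$ and preserves $J$, so orientations play no role.

For the disc and the cylinder, the claim was shown in Subsection 4.1. For a pair of pants of area $3t$, equations (2.2) and (4.2) give

$$
Z(x_1,x_2,x_3)=\int\prod_jK_t(x_j,e^{i\vartheta^j})\,\mathsf m(d\vartheta).
$$

By Lemma 4.1, the function (4.4) is then a constant multiple of

$$
\int\prod_jJ(\theta^j)J(\vartheta^j)K_t(e^{i\theta^j},e^{i\vartheta^j})\,\mathsf n(d\vartheta),
$$

which is log-concave by Prékopa's theorem.

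Every other surface with boundary is glued from pairs of pants. By (2.2), gluing two boundary circles means giving them inverse classes and integrating against $J^2d\theta$. This supplies one factor $J$ to each of the two circles. So Prékopa's theorem applies again, and the claim is proved.

It follows that $J(\theta)Z'(e^{i\theta})$ is log-concave, first when the remaining boundary classes have distinct eigenvalues, and then in general by continuity. By (Y1), the density of $\theta(H_\gamma)$ is proportional to

$$
J(\theta)K_a(x,e^{i\theta})\cdot J(\theta)Z'(e^{i\theta}).
$$

We conclude by (4.1). ∎

## 5 Convergence for simple loops

Define the logarithmic energy

$$
\mathcal E(\mu)=-\iint\log|e^{i\theta}-e^{i\theta'}|\,\mu(d\theta)\mu(d\theta')=\sum_{k\ge1}\frac{|\hat\mu(k)|^2}k .
$$

Hiai & Petz [17] showed that, under Haar measure on $U(N)$, the measure $\mu_g$ satisfies a large deviation principle with speed $N^2$ and rate function $\mathcal E$. The same holds on $SU(N)$. Indeed, dividing a Haar unitary by the principal $N$th root of its determinant gives a Haar element of $SU(N)$, and moves each eigenangle by at most $2\pi/N$.

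### 5.1 The limit of the kernel

**Lemma 5.1.** *For each $T>0$ there is a continuous function $F_T$ on $\mathcal P^2$ such that*

$$
\sup_{x,y}|F^N_T(x,y)-F_T(\mu_x,\mu_y)|\to0.
$$

The proof adapts the dynamical method of Cabanal-Duvillard & Guionnet [4] and Guionnet & Zeitouni [14]. The Poisson kernel replaces the Cauchy law used for smoothing in [14].

*Proof.* By Lemma 3.1(d), the functions $F^N_T$ extend to a bounded, uniformly Lipschitz family on $\mathcal P^2$. Let $F,F'$ be two subsequential uniform limits. Measures of finite energy are dense. So it suffices to show that $F'(\mu_0,\mu_1)\ge F(\mu_0,\mu_1)$ when $\mathcal E(\mu_1)<\infty$. Set $I_*=\mathcal E(\mu_1)-F(\mu_0,\mu_1)$.

For $k\ge1$, set

$$
Q_k(\mu)=\hat\mu(k)+\sum_{l=1}^{k-1}\hat\mu(l)\hat\mu(k-l).
$$

A *controlled path* is a continuous map $\nu:[0,T]\to\mathcal P$ together with a real function $u\in L^2(\nu_t(d\theta)\,dt)$. We require that $\int u_t\,d\nu_t=0$ for almost all $t$ and that, for all $k\ge1$,

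$$
\hat\nu_t(k)=\hat\nu_0(k)+\int_0^t\Big(-\frac k2Q_k(\nu_s)+ik\int e^{ik\theta}u_s\,d\nu_s\Big)ds.\tag{5.1}
$$

Its *cost* is $\frac12\iint u_t^2\,d\nu_t\,dt$.

Within this proof, let $U_t=V_tx_N$ and let $\mathbb P$ be the law of the Brownian motion $B$. Suppose that under another law $B$ has drift $ic_t$, with $c_t$ Hermitian and traceless. By Itô's formula and (2.1),

$$
\operatorname{tr}U_t^k=\operatorname{tr}U_0^k+\int_0^t\Big(-\frac k2Q_k(\mu_{U_s})+ik\operatorname{tr}(c_sU_s^k)\Big)ds+e_t(k),\tag{5.2}
$$

where $\mathbb E\sup_t|e_t(k)|\le C_{k,T}/N$.

**Step 1: there is a controlled path from $\mu_0$ to $\mu_1$ of cost at most $I_*$.** Work along the subsequence defining $F$, with $\mu_{x_N}\to\mu_0$. The class of $U_T$ has law $K_T(x_N,g)\,dg$. By the Hiai–Petz lower bound, there exist $\delta_N\to0$ such that the events $A_N=\{d(\mu_{U_T},\mu_1)<\delta_N\}$ satisfy

$$
-\log\mathbb P(A_N)\le N^2(I_*+o(1)).
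$$

The left-hand side is the entropy of $\mathbb Q=\mathbb P(\cdot\mid A_N)$ relative to $\mathbb P$. By Föllmer's theorem [11], under $\mathbb Q$ the process $B$ has an adapted drift $ic_t$, and this entropy equals $\frac12N^2\,\mathbb E_{\mathbb Q}\int_0^T\operatorname{tr}c_t^2\,dt$. By Markov's inequality, we can pick for each $N$ an outcome in $A_N$ so that

$$
\limsup_N\frac12\int_0^T\operatorname{tr}c_t^2\,dt\le I_*,\qquad\sup_t|e_t(k)|\to0\quad\text{for every }k.
$$

For these outcomes, (5.2) shows that each moment of $\mu_{U_t}$ is asymptotically equicontinuous in $t$. Pass to a subsequence along which $\mu_{U_t}\to\nu_t$ uniformly, and along which the functionals

$$
\varphi\mapsto\int_0^T\operatorname{tr}(\varphi_t(U_t)c_t)\,dt
$$

converge weakly on $C([0,T]\times\mathbb T)$. By Cauchy–Schwarz, the limit functional has norm at most $\sqrt{2I_*}$ on $L^2(\nu_t\,dt)$, so it is represented by some $u$. It vanishes on functions of $t$ alone, because $c_t$ is traceless. Passing to the limit in (5.2) gives (5.1).

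**Step 2: smoothing.** Let $\pi_\varepsilon$ be the Poisson kernel, with Fourier coefficients $e^{-\varepsilon|k|}$. Set

$$
\rho_t=\pi_\varepsilon*\nu_t,\qquad v_t=\frac{\pi_\varepsilon*(u_t\nu_t)}{\rho_t}.
$$

We have $Q_k(\rho_t)=e^{-\varepsilon k}Q_k(\nu_t)$, so $(\rho,v)$ is a controlled path. By Cauchy–Schwarz, its cost is at most $I_*$.

The densities $\rho_t$ are holomorphic and bounded away from zero on a strip around the real axis, uniformly in $t$. Write $v_t=\sum_lv_t^{(l)}e^{il\theta}$. Then, for some $\alpha_0>0$, the function

$$
\omega(t)=\sum_l|v_t^{(l)}|\,e^{\alpha_0|l|}
$$

is bounded by a multiple of $\|u_t\|_{L^2(\nu_t)}$. In particular $\omega\in L^2[0,T]$.

**Step 3: the smoothed path can be followed.** Work along the subsequence defining $F'$, now with $\mu_{x_N}\to\rho_0$. By Girsanov's theorem, there is a law $\mathbb Q$ under which $B$ has drift $ic_t$ with $c_t=v_t(U_t)-\operatorname{tr}v_t(U_t)$. For $k\in\mathbb Z$ set

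$$
\epsilon_k(t)=\limsup_N\mathbb E_{\mathbb Q}|\operatorname{tr}U_t^k-\hat\rho_t(k)|\le2.
$$

Subtract (5.1) from (5.2) and use $\int v_t\,d\rho_t=0$. For $k\ge1$ we obtain

$$
\epsilon_k(t)\le k\int_0^t\Big(\sum_{l=1}^k\epsilon_l+\sum_{l\in\mathbb Z}|v_s^{(l)}|(\epsilon_{k+l}+\epsilon_l+\epsilon_k)\Big)ds .
$$

We now use Ovsyannikov's iteration. Set $M(t,\alpha)=\sup_ke^{-\alpha|k|}\epsilon_k(t)$ and $\tilde\omega=3\omega+(1-e^{-\alpha_0/2})^{-1}$. For $\alpha_0/2\le\alpha'<\alpha\le\alpha_0$,

$$
M(t,\alpha)\le\frac1{\alpha-\alpha'}\int_0^t\tilde\omega(s)M(s,\alpha')\,ds .
$$

Iterating $n$ times, with steps $\alpha_0/(2n)$, gives

$$
M(t,\alpha_0)\le2\Big(\frac{2e}{\alpha_0}\int_0^t\tilde\omega\Big)^n.
$$

So all $\epsilon_k$ vanish while $\int_0^t\tilde\omega<\alpha_0/(2e)$. Repeating the argument finitely many times, they vanish on $[0,T]$. Thus $\mu_{U_t}\to\rho_t$ in $\mathbb Q$-probability.

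It follows that the relative entropy satisfies $\mathrm{Ent}(\mathbb Q|\mathbb P)\le N^2(I_*+o(1))$. It follows also that $\mathbb Q(A)\to1$ for $A=\{d(\mu_{U_T},\rho_T)\le\delta\}$ and any $\delta>0$. The entropy inequality

$$
\log\mathbb P(A)\ge-\frac{\mathrm{Ent}(\mathbb Q|\mathbb P)+\log2}{\mathbb Q(A)}
$$

then gives $\liminf N^{-2}\log\mathbb P(A)\ge-I_*$. Apply the Hiai–Petz upper bound and let $\delta\to0$ to get

$$
F'(\pi_\varepsilon*\mu_0,\pi_\varepsilon*\mu_1)-\mathcal E(\pi_\varepsilon*\mu_1)\ge-I_*.
$$

Finally, as $\varepsilon\to0$ we have $\mathcal E(\pi_\varepsilon*\mu_1)\uparrow\mathcal E(\mu_1)$. Hence $F'(\mu_0,\mu_1)\ge F(\mu_0,\mu_1)$. ∎

### 5.2 Proof of Proposition 2.5

**The spectral measure.** The density of $U_r$ is $K_r(x_N,g)K_{T-r}(g,y_N)/K_T(x_N,y_N)$. By Lemma 5.1 and Varadhan's lemma, $\mu_{U_r}$ satisfies a large deviation principle with rate function

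$$
I(\mu)=\mathcal E(\mu)-F_r(\mu_0,\mu)-F_{T-r}(\mu,\mu_1)+F_T(\mu_0,\mu_1).
$$

Let $\nu$ be a zero of $I$. Each neighbourhood of $\nu$ has probability $e^{-o(N^2)}$. On the other hand, by (4.1), the bound (2.4) holds for $U_r$ with $a=r$. Together these force $\mathbb E\mu_{U_r}\to\nu$, and then $\mu_{U_r}\to\nu$ in probability. So the zero is unique, and we call it $\nu_r$. It has finite energy and therefore no atoms.

**Weak convergence of the drift.** Let $\varphi$ be smooth and real on $\mathbb T$. Let $\nu^s$ be the image of $\nu_r$ under $\theta\mapsto\theta+s(\varphi(\theta)-\nu_r(\varphi))$. With $X=i(\varphi(U_r)-\operatorname{tr}\varphi(U_r))$, set

$$
\psi_N^-(s)=F^N_r(x_N,e^{sX}U_r),\qquad\psi_N^+(s)=F^N_{T-r}(e^{sX}U_r,y_N).
$$

For each $s$, these converge in probability to $\psi^-(s)=F_r(\mu_0,\nu^s)$ and $\psi^+(s)=F_{T-r}(\nu^s,\mu_1)$ respectively. By Lemma 3.1(a), all four functions become convex on adding a fixed multiple of $s^2$. In particular, the left derivative of $\psi^\pm$ at $0$ is at most its right derivative.

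Since $(\varphi(\theta)-\varphi(\theta'))\cot((\theta-\theta')/2)$ is bounded, $\mathcal E(\nu^s)$ is differentiable at $s=0$. Also, $\psi^-(s)+\psi^+(s)-\mathcal E(\nu^s)$ is maximal at $s=0$. So the right derivative of $\psi^-+\psi^+$ at $0$ is at most its left derivative. Hence $\psi^-$ is differentiable at $0$.

Derivatives of convex functions converge at points where the limit is differentiable. Therefore

$$
\operatorname{tr}(\varphi(U_r)b_r(U_r))=(\psi_N^-)'(0)\to(\psi^-)'(0)\quad\text{in probability}.
$$

The limit is linear in $\varphi$. By Lemma 3.1(b), its modulus is at most $(2\pi/r)\int|\varphi|\,d\nu_r$. So it equals $\int\varphi f_r\,d\nu_r$ for some $f_r\in L^\infty(\nu_r)$.

**Strong convergence of the drift.** Write $b_r(U_r)=\beta(U_r)$ as in Lemma 3.1(c). Then $\beta$ has total variation at most $4\pi/r$ around the circle. Divide $\mathbb T$ into $m$ equal arcs $A$. Let $f^{(m)}$ be equal on each arc to the $\nu_r$-average of $f_r$, or to $0$ if the arc is $\nu_r$-null. Then

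$$
\int|\beta-f^{(m)}|\,d\mu_{U_r}\le\frac{4\pi}r\max_A\mu_{U_r}(A)+\sum_A\Big|\int_A(\beta-f^{(m)})\,d\mu_{U_r}\Big| .
$$

Since $\beta$ is bounded and $\nu_r$ has no atoms, the weak convergence just proved extends to indicators of arcs. So the last sum tends to $0$ in probability. Hence

$$
\limsup_N\mathbb E\|b_r(U_r)-q(U_r)\|_1\le\frac{4\pi}r\max_A\nu_r(A)+\int|f^{(m)}-q|\,d\nu_r .
$$

As $m\to\infty$, the first term vanishes and $f^{(m)}\to f_r$ in $L^1(\nu_r)$. ∎

## 6 Makeenko–Migdal equations

Fix $n\ge1$ and $r,\eta>0$ with $r<T-\eta$. Let

$$
\Delta=\{t\in\mathbb R^n:r\le t_1\le\dots\le t_n\le T-\eta\},\qquad\mathbf r=(r,\dots,r).
$$

A *trace polynomial* is a formal polynomial $R$ in the symbols $\operatorname{tr}w$, where $w$ runs over words in $g_0^{\pm1},\dots,g_n^{\pm1}$. Its Wilson loop function is

$$
W_R(t)=\mathbb E\,R(U_r,U_{t_1},\dots,U_{t_n}),\qquad t\in\Delta .
$$

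### 6.1 The completed equations

Set $t_0=r$, $t_{n+1}=T-\eta$ and $s_k=t_k-t_{k-1}$. For a function $\Psi$ on $G^{n+2}$, write

$$
\langle\Psi\rangle=\int\Psi\prod_{k=1}^{n+1}p_{s_k}(g_kg_{k-1}^{-1})\,dg_0\cdots dg_{n+1}.
$$

Then $W_R=\langle h^-(g_0)\,R\,h^+(g_{n+1})\rangle/K_T(x_N,y_N)$, where $h^-=K_r(\cdot,x_N)$ and $h^+=K_\eta(\cdot,y_N)$.

Let $L_a^j$ denote $L_a$ acting on $g_j$, and write $L^j\cdot L^k=\sum_aL^j_aL^k_a$. Multiply on the left, by a common element of $G$, either all the $g_j$ with $j\ge k$ or all the $g_j$ with $j<k$. As the heat kernel is central, only its $k$th factor changes. So the heat equation and integration by parts give

$$
\partial_{s_k}\langle\Psi\rangle=\frac12\Big\langle\sum_a\Big(\sum_{j\ge k}L_a^j\Big)^2\Psi\Big\rangle=\frac12\Big\langle\sum_a\Big(\sum_{j<k}L_a^j\Big)^2\Psi\Big\rangle .
$$

Write $\partial_k=\partial_{t_k}=\partial_{s_k}-\partial_{s_{k+1}}$ for $1\le k\le n$. We obtain a forward and a backward equation:

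$$
\partial_k\langle\Psi\rangle=\Big\langle\Big(\tfrac12L^k\cdot L^k+\sum_{j>k}L^k\cdot L^j\Big)\Psi\Big\rangle,\tag{6.1}
$$

$$
\partial_k\langle\Psi\rangle=-\Big\langle\Big(\tfrac12L^k\cdot L^k+\sum_{j<k}L^k\cdot L^j\Big)\Psi\Big\rangle.\tag{6.2}
$$

Equation (6.1) requires no regularity in $g_0$.

By (2.1), the operator in (6.2) sends $R$ to $\mathcal S_kR+N^{-2}\mathcal S'_kR$, where $\mathcal S_k$ and $\mathcal S_k'$ are linear maps on trace polynomials that do not depend on $N$. The map $\mathcal S_k$ splits one trace into two. It acts on one factor of a product at a time, so it is a derivation.

For a matrix $Y$, let $\mathcal D_k^Y$ be the derivation which replaces one letter $g_k$ by $Yg_k$, or one letter $g_k^{-1}$ by $-g_k^{-1}Y$, summed over all such letters. In (6.2), the terms where a derivative falls on $h^-$ combine into an insertion of $\nabla\log h^-=ib_r$. This proves the following.

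**Proposition 6.1.** *For every trace polynomial $R$ and $1\le k\le n$,*

$$
\partial_kW_R=-W_{\mathcal S_kR}-N^{-2}W_{\mathcal S_k'R}-\mathbb E\big[(\mathcal D_k^{\,ib_r(U_r)}R)(U_r,U_{t_1},\dots,U_{t_n})\big].\tag{6.3}
$$

To see the relation with the usual equations, suppose that $R=\operatorname{tr}w$ and that each of $g_1,\dots,g_n$ occurs once in $w$. The same computation with right derivatives inserts $ib_r(U_r)$ on the other side of each letter. If $g_j^{\varepsilon}$ and $g_k^{\varepsilon'}$ are adjacent in $w$, we may put both insertions between them. They then cancel in $(\varepsilon\partial_j-\varepsilon'\partial_k)W_R$, leaving only splitting terms. These are the Makeenko–Migdal equations, and they govern $n-1$ of the $n$ directions. Equation (6.3) supplies the remaining one. The inserted matrix is evaluated at the fixed time $r$, so further derivatives in $t$ never act on it.

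### 6.2 Analyticity in the areas

**Proposition 6.2.** *Let $R=\operatorname{tr}(Y(g_0)w_0)\prod_{j\ge1}\operatorname{tr}w_j$, where $Y$ is a bounded measurable matrix-valued function and the words have total length $\ell$. Then $W_R$ is smooth on $\Delta$, up to the boundary. For every multi-index $\alpha$ with $|\alpha|=k$,*

$$
|\partial^\alpha W_R|\le(C\sqrt k)^k\,\mathbb E\|Y(U_r)\|_1 ,
$$

*where $C$ depends only on $\ell$ and $\eta$, and $0^0=1$.*

*Proof.* Apply (6.1) repeatedly to $\Psi=h^-Rh^+$. We claim that after $k$ steps the integrand is a sum of at most $(2\ell^2+\ell)^k$ terms of the form

$$
h^-(g_0)\sum_{a_1,\dots,a_m}\Theta(X_{a_1},\dots,X_{a_m})\,(L_{a_1}\cdots L_{a_m}h^+)(g_{n+1}),\qquad m\le k.
$$

Here $\Theta$ is a constant of modulus at most $1$ times a product of normalized traces. In this product, each of the $\ell$ original letters, the matrix $Y(g_0)$ and each argument of $\Theta$ appears exactly once.

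Indeed, consider the next application of (6.1), in direction $t_p$. The operators $L^p\cdot L^j$ with $p\le j\le n$ act on at most $\ell^2$ ordered pairs of letters in all. By (2.1), each pair gives two terms of the same form. The operator $L^p\cdot L^{n+1}$ gives at most $\ell$ terms, in which $m$ increases by one. This proves the claim.

The letters are unitary, so

$$
|\Theta(Y_1,\dots,Y_m)|\le\|Y(g_0)\|_1\prod_j\|Y_j\|.
$$

By Lemma 3.3, each term is bounded by $(C_\eta\sqrt m)^m\,\|Y(g_0)\|_1\,h^-h^+$. Integration gives the stated bound. The integrands are bounded, and continuous in $g_1,\dots,g_{n+1}$, so each derivative extends continuously to the boundary of $\Delta$. ∎

### 6.3 Proof of Theorem 2.2

For trace polynomials $R,R'$, set $C_{R,R'}=W_{RR'}-W_RW_{R'}$. We prove the following statement by induction on $m$.

*For all $R,R'$ and all $|\alpha|=m$, the number $\partial^\alpha W_R(\mathbf r)$ converges as $N\to\infty$ to a limit determined by $(\nu_r,f_r)$, and $\partial^\alpha C_{R,R'}(\mathbf r)\to0$.*

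At $t=\mathbf r$, all arguments equal $U_r$, so $R$ is a polynomial in the moments of $\mu_{U_r}$. The case $m=0$ thus follows from Proposition 2.5.

Assume the statement for $m$, and let $|\alpha|=m$ and $1\le k\le n$. Let $q$ be a trigonometric polynomial, so that $q(g_0)$ is a linear combination of powers of $g_0$. Then

$$
\mathcal M=-\mathcal S_k-\mathcal D_k^{\,iq(g_0)}
$$

is a derivation of the algebra of trace polynomials. Equation (6.3) reads

$$
\partial_kW_R=W_{\mathcal MR}+e_R .
$$

The error $e_R$ consists of $-N^{-2}W_{\mathcal S_k'R}$ and finitely many functions of the type considered in Proposition 6.2, with $Y=b_r-q$. Their number, coefficients and word lengths do not depend on $q$. By Propositions 6.2 and 2.5, for every multi-index $\alpha'$,

$$
\limsup_N|\partial^{\alpha'}e_R(\mathbf r)|\le C_{R,\alpha',\eta}\int|f_r-q|\,d\nu_r.\tag{6.4}
$$

The right-hand side can be made arbitrarily small by the choice of $q$. For each $q$, the inductive hypothesis shows that $\partial^\alpha W_{\mathcal MR}(\mathbf r)$ converges. Hence $\partial^\alpha\partial_kW_R(\mathbf r)$ is a Cauchy sequence, and its limit is determined by $(\nu_r,f_r)$.

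Since $\mathcal M$ is a derivation,

$$
\partial_kC_{R,R'}=C_{\mathcal MR,R'}+C_{R,\mathcal MR'}+e_{RR'}-e_RW_{R'}-W_Re_{R'} .
$$

Apply $\partial^\alpha$ at $\mathbf r$. The first two terms tend to $0$ by the inductive hypothesis. By (6.4) and Proposition 6.2, the upper limit of the rest is at most a constant, independent of $q$, times $\int|f_r-q|\,d\nu_r$. So $\partial^\alpha\partial_kC_{R,R'}(\mathbf r)\to0$, and the induction is complete.

Now apply Proposition 6.2 with $Y=1$. It shows that $W_R$ is the sum on $\Delta$ of its Taylor series at $\mathbf r$. For $z\in\mathbb C^n$, the terms of degree $k$ are bounded in total by

$$
C_R\,\frac{(C\sqrt k)^k}{k!}\Big(\sum_j|z_j-r|\Big)^k ,
$$

uniformly in $N$. This bound is summable in $k$. So $W_R$ converges uniformly on $\Delta$ to the restriction of an entire function. The Taylor series of $C_{R,R'}$ is dominated in the same way, so $C_{R,R'}\to0$ uniformly on $\Delta$.

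Take $R=\operatorname{tr}w(g_1,\dots,g_n)$ and $R'=\operatorname{tr}w^{-1}$. Then $C_{R,R'}$ is the variance of $\operatorname{tr}w(U_{t_1},\dots,U_{t_n})$, and the theorem follows for $t\in\Delta$. As $r$ and $\eta$ decrease, the entire functions so obtained agree on an open subset of $\mathbb R^n$, so they coincide.

Finally, by Lemma 3.2, $\operatorname{tr}w(U_{t_1},\dots,U_{t_n})$ is continuous in $L^2$ as a function of the times, uniformly in $N$. The conclusion therefore extends to all $0\le t_1\le\dots\le t_n\le T$. ∎

## 7 Extension to loops of finite length and to other surfaces

### 7.1 Proof of Theorem 2.1

Every piecewise geodesic loop is drawn in some graph. For such loops, convergence follows from (Y2) and Theorem 2.2.

For general loops we use an extension theorem of Lévy [19, Theorem 3.3.1]. Let $\mathcal G$ be a complete metric group whose translations and inversion are isometries. Let $\mathbf H$ be a multiplicative map from piecewise geodesic paths to $\mathcal G$. Suppose that, for some constant $C$, every sufficiently short simple loop $s$ bounding a disc $D_s$ satisfies

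$$
\operatorname{dist}(1,\mathbf H_s)\le C\sqrt{|D_s|}.
$$

Then $\mathbf H$ extends to all paths of finite length, continuously for convergence in length with fixed endpoints.

As in Cébron, Dahlqvist & Gabriel [6], we apply this to all $N$ at once. Let $\mathcal G$ be the group of sequences $(g_N)$ of random elements of $SU(N)$, with distance $\sup_N(\mathbb E\|g_N-g_N'\|_2^2)^{1/2}$. Let $\mathbf H$ be the sequence of holonomy fields. Choosing a graph in which $D_s$ is a face, we obtain the required bound from (Y2) and Lemma 3.2. By continuity in probability, each coordinate of the extension is the original holonomy field.

Thus $l\mapsto\operatorname{tr}H_l$ is continuous in $L^2$, uniformly in $N$. Every loop of finite length is a limit of piecewise geodesic loops with the same base point. This gives convergence for all $l$, and continuity of the limit in $l$.

It remains to prove continuity in the boundary data. Let $(\mu_0^j,\mu_1^j)\to(\mu_0,\mu_1)$. Choose increasing $N_j$, and boundary conditions in $SU(N_j)$ whose spectral measures are within $1/j$ of $(\mu^j_0,\mu^j_1)$, such that

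$$
|\mathbb E\operatorname{tr}H_l-\Phi^\Sigma_{\mu_0^j,\mu_1^j}(l)|\le1/j.
$$

These boundary conditions can be completed to a sequence satisfying (2.3). Hence $\Phi^\Sigma_{\mu_0^j,\mu_1^j}(l)\to\Phi^\Sigma_{\mu_0,\mu_1}(l)$. ∎

### 7.2 Proof of Theorem 2.3

The variance bound was deduced from Proposition 2.4 in Subsection 2.5.

Write $\mathbb E^D_{x,y}$ for expectation under the Yang–Mills measure on $D$ with boundary conditions $x,y$. Since $\mathcal P^2$ is compact, Theorem 2.1 implies that

$$
\sup_{x,y}\ \mathbb E^D_{x,y}\big|\operatorname{tr}H_l-\Phi^D_{\mu_x,\mu_y}(l)\big|^2\to0 ,
$$

where $x=1$ if $D$ is a disc. By (Y1), it follows that, on $\Sigma$,

$$
\operatorname{tr}H_l-\Phi^D_{\mu_x,\mu_{H_\gamma}}(l)\to0\quad\text{in }L^2 .
$$

By (2.4), $d(\mu_{H_\gamma},\bar\mu_N)\to0$ in probability. The function $\Phi^D_{\mu_0,\mu_1}(l)$ is bounded and uniformly continuous in $(\mu_0,\mu_1)$, so we may replace $\mu_{H_\gamma}$ by $\bar\mu_N$. ∎
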